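\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Sph}{\mathbb S}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator*{\colim}{colim}

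\title{Arithmetic duality for the algebraic $K$-theory\\ of the $K(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of local Tate duality for the $K(n+1)$-localized algebraic $K$-theory of every finite Galois extension of the $K(n)$-local sphere, at all primes and all heights $n\ge1$. This establishes the arithmetic duality proposed by Rognes for these rings, in its $K(n+1)$-local form. The Gross--Hopkins dual of the localized $K$-theory spectrum is an invertible module over it, and at large primes multiplication gives a perfect pairing on its homotopy modulo $(p,v_1,\dots,v_n)$. The duality comes from a group of automorphisms of the separable closure of $\FF_{p^{n+1}}((x))$, which we show is a Poincar\'e duality group of dimension $n^2+n+2$.
\end{abstract}

\tableofcontents

\section{Introduction}

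\subsection{Background}

For a finite extension $F$ of $\QQ_p$, local Tate duality says that the cup product
\[
H^s(F;\FF_p(t))\times H^{2-s}(F;\FF_p(1-t))\longrightarrow H^2(F;\FF_p(1))\cong\FF_p
\]
is a perfect pairing of finite groups. Thomason's descent spectral sequence \cite{Tho} turns this into a self-duality of the $K(1)$-localized algebraic $K$-theory of $F$.

At chromatic height $n$, the place of these fields is taken by the finite Galois extensions of the $K(n)$-local sphere $\Sph_{K(n)}$, in the sense of \cite{RogG}. Their $K$-theory has height $n+1$. The first sign that duality persists came from the Adams summand $\ell$. Ausoni and Rognes \cite{AR} computed its $v_2$-periodic $K$-theory for $p\ge5$, and the answer is symmetric, with top class $\partial\lambda_1\lambda_2$. Rognes proposed that such groups are computed by a cohomology theory with coefficients $\FF_{p^{n+1}}(t)$, coming from Lubin--Tate theory of height $n+1$, and that this theory satisfies an \emph{arithmetic duality} like Tate's (see \cite[\S3]{RogR} and \cite{RogI}).

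The evidence so far has been computational, and mostly concerns connective rings such as $\ell$, to which trace methods apply directly (see for example \cite{HRW}). Devalapurkar, Hahn and Rognes have announced a duality for the syntomic cohomology of rings of this kind. For finite extensions of $\Sph_{K(n)}$ itself, computations are available when $n=1$, by Burklund--Hahn--Levy--Schlank \cite[\S7]{BHLS} (see also \cite{DHLY}). Their work shows that the telescopic $K$-groups of such extensions can be infinite. The natural setting for a duality of finite groups is therefore the $K(n+1)$-localization
\[
\cK(B):=L_{K(n+1)}K(B),
\]
and this is the form of the problem that we solve.

\subsection{Arithmetic Duality}

Fix a prime $p$ and an integer $n\ge1$, and put
\[
h=n+1,\qquad q=p^h,\qquad d=n^2+n+2,\qquad e=1+p+\dots+p^n .
\]
Let $I_h$ be the Gross--Hopkins dualizing spectrum at height $h$. For a $K(h)$-local spectrum $X$ and a finite complex $Z$ of type $h$, the homotopy groups of $\Hom(X\otimes Z,I_h)$ are the Pontryagin duals of those of $X\otimes Z$.

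\begin{theorem}[Arithmetic Duality, Theorem~\ref{gorenstein}]\label{A}
Let $B$ be a finite Galois extension of $\Sph_{K(n)}$. Then $\cK(B)\otimes Z$ has finite homotopy groups for every finite complex $Z$ of type $h$, and $\Hom(\cK(B),I_h)$ is an invertible $K(h)$-local $\cK(B)$-module.
\end{theorem}

We do not identify this invertible module in general. At large primes, however, the duality becomes explicit. By a \emph{Smith--Toda ring} we mean a $K(h)$-local spectrum $V$ with a unital multiplication whose Lubin--Tate homology is $E_*/(p,v_1,\dots,v_n)$. An example is $L_{K(2)}V(1)$ for $n=1$ and $p\ge5$. By the usual sparseness argument, one exists whenever $p$ is large relative to $n$.

\begin{theorem}[Perfect Pairing, Theorem~\ref{pairing}]\label{B}
Let $B$ be as above, let $V$ be a Smith--Toda ring, and assume $2p-1>d$. Put $R_*=\FF_q\otimes V_*\cK(B)$. There is a linear form $R_{2e-d}\to\FF_q$ for which multiplication gives perfect pairings
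\[
R_i\times R_{2e-d-i}\longrightarrow\FF_q\qquad(i\in\ZZ).
\]
\end{theorem}

For $n=1$ we have $2e-d=2p-2$. Modulo $|v_2|$, this is the degree of $\partial\lambda_1\lambda_2$ times the class $\zeta$ of degree $-1$, as the height one computations suggest.

\subsection{Galois Cohomology}

Both results follow from a duality in the cohomology of a profinite group. The Morava stabilizer group $G$ of height $h$ acts on $\FF_q((x))$ by substitution. Let $\Pi$ be the group of automorphisms of the separable closure of $\FF_q((x))$ that extend an element of $G$. Write $\FF_q(1)$ for the character by which $G$ acts on $(x)/(x^2)$.

\begin{theorem}[Theorems~\ref{PD} and \ref{ss}, Corollary~\ref{cup}]\label{C}
The group $\Pi$ is a Poincar\'e duality group at $p$ of dimension $d$. To every finite Galois extension $B$ of $\Sph_{K(n)}$ is attached an \'etale $\FF_q$-algebra $\cL_B$ of the same degree, with an action of $\Pi$, such that:
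\begin{enumerate}
\item Cup product and trace give perfect pairings of finite-dimensional vector spaces
\[
H^s(\Pi;\cL_B(t))\times H^{d-s}(\Pi;\cL_B(e-t))\longrightarrow H^d(\Pi;\FF_q(e))\cong\FF_q .
\]
\item For every Smith--Toda ring $V$ there is a multiplicative spectral sequence
\[
H^s(\Pi;\cL_B(t))\Longrightarrow\FF_q\otimes V_{2t-s}\cK(B).
\]
\end{enumerate}
\end{theorem}

The dimension $d$ is the sum of $n+2$, which is the dimension seen for $\QQ_p$ and for $\ell$, and $n^2$, which is the dimension of the Galois group of $\Sph_{K(n)}$. It is finite even when the stabilizer groups have $p$-torsion.

\subsection{Outline of the Proof}

\subsubsection{Reduction to Frobenius Fixed Points}

We study $\TC(U\otimes\THH(R))$ for suitable cyclotomic rings $U$ of height $n$, built from the $C_p$-Tate construction on Lubin--Tate theory of height $h$. Every such $U$ is an algebra over $\THH(U^\natural)$ for a ring $U^\natural$ of height $n$. Together with the purity theorem of \cite{LMMT,CMNN}, this shows that $K(h)$-locally the functor depends only on $L_{K(n)}R$. We then choose $U$ so that $B$ splits over $U^\natural$. This expresses the Lubin--Tate homology of $\cK(B)$ through the Frobenius of a finite \'etale algebra over $\FF_q((x^{1/p^\infty}))$.

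Several ingredients have precedents. The rings $U$ are shifts in the sense of \cite[\S IV.4]{NS}. Shifts are related to $\THH(\ZZ)$ in \cite{DR}, and the comparison of a cyclotomic spectrum with its shift is the mechanism behind the Beilinson fiber square \cite{AMMN}. Yuan \cite{Yuan} used the Tate construction on Lubin--Tate theory to prove redshift. Our \'etale algebras are finite levels of the Igusa tower, which also appears in the study of chromatic splitting in coheight one \cite{BMR}.

\subsubsection{Reduction to a Local Field}

The group $G$ contains $\cO_F^\times$, where $F$ is the unramified extension of $\QQ_p$ of degree $h$. By the theory of the field of norms, its preimage in $\Pi$ is the absolute Galois group of $F$. This subgroup has codimension $h^2-h$. It is not normal, so the usual result on extensions of duality groups does not apply. Instead we compare the two dualizing complexes using finite generation over the Iwasawa algebra of $\cO_F^\times$. Local Tate duality for $F$ then gives duality for $\Pi$ in dimension $h^2-h+2=d$.

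\subsection{Conventions}

We write $L=L_{K(h)}$ and denote the circle group by $\TT$. Commutative ring spectra are $\mathbb E_\infty$-rings. Tensor products of $K(h)$-local spectra are $K(h)$-localized, while Tate constructions are formed in spectra. We write $C(-,-)$ for continuous functions and $(-)^\vee$ for Pontryagin duals. Group cohomology is continuous.

\section{Purity with Coefficients}

In this section we show that topological cyclic homology with certain coefficients is insensitive, after applying $L$, to $K(n)$-equivalences of rings.

\subsection{Recollections}

A \emph{cyclotomic spectrum} is a spectrum $X$ with $\TT$-action and an equivariant map $\varphi_X\colon X\to X^{tC_p}$, where $\TT/C_p$ is identified with $\TT$. We put
\[
\TC(X)=\Eq\big(\can,\varphi_X^{h\TT}\colon X^{h\TT}\rightrightarrows(X^{tC_p})^{h\TT}\big).
\]
For $X$ bounded below, the target is the $p$-completion of $X^{t\TT}$, and $(X_{hC_p})^{tC_p}=0$ \cite[Lemmas II.4.2 and I.2.1]{NS}. We need two deeper results.

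\begin{thm}[Purity, {\cite{LMMT,CMNN}}]\label{purity}
For a ring spectrum $R$ there is a natural equivalence $LK(R)\simeq L\TC(\tau_{\ge0}R)$, and this functor inverts $T(n)\oplus T(h)$-equivalences.
\end{thm}

\begin{thm}[{\cite[Theorem G]{CMM}}]\label{colimits}
The functor $\TC/p$, and hence $L\TC$, preserves colimits of connective cyclotomic spectra.
\end{thm}

Bounded above spectra are $T(i)$-acyclic for $i\ge1$. So are their Tate constructions for $C_p$ and $\TT$, which are filtered colimits of bounded above spectra. We use this without comment to pass to connective covers.

\begin{lem}\label{null}
Let $X$ be a bounded below cyclotomic spectrum with $\varphi_X\simeq0$, and let $R$ be a connective $K(h)$-acyclic ring spectrum. Then $L\TC(X\otimes\THH(R))=0$.
\end{lem}

\begin{proof}
The Frobenius of the tensor product is null, so its $\TC$ is $p$-adically $\Sigma(X\otimes\THH(R))_{h\TT}$. This is $K(h)$-acyclic because $\THH(R)$ is.
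\end{proof}

\subsection{Frobenius Lifts}

A \emph{Frobenius lift} on a spectrum $M$ with $\TT$-action is an equivariant map $M\to M^{hC_p}$. Equivalently, it is a map $p^*M\to M$, where $p^*$ is restriction along the $p$-th power map of $\TT$. It makes $M$ a cyclotomic spectrum. Limits, colimits and connective covers of spectra with Frobenius lift are formed on underlying spectra. The free object on a spectrum $X$ is $\cP\otimes X$, where
\[
\cP=\bigoplus_{j\ge0}\Sigma^\infty_+\TT/C_{p^j}.
\]
By \cite[\S IV.3]{NS}, $\cP$ is a cyclotomic direct summand of $\THH(\Sph[t])$, namely the part whose weight is a power of $p$.

\begin{defn}
For $M$ with Frobenius lift and a connective ring spectrum $R$, let
\[
\Psi(M,R)=L\TC(\tau_{\ge0}M\otimes\THH(R)).
\]
\end{defn}

The combination of purity, bar resolutions and higher semiadditivity in the next proof is also used in \cite{BMCSY}.

\begin{prop}\label{Psi}
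\leavevmode
\begin{enumerate}
\item $\Psi(M,-)$ inverts $T(n)\oplus T(h)$-equivalences.
\item On $K(h)$-local spectra with Frobenius lift, $\Psi(-,R)$ preserves colimits and homotopy fixed points of finite groups.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be connective. Its bar resolution has terms $\cP\otimes X_j$, where $X_j$ is the underlying spectrum of $\cP^{\otimes j}\otimes M$. By Theorem~\ref{colimits}, $\Psi(M,R)$ is the realization of the spectra $L(X_j\otimes\Psi(\cP,R))$. Since $\Psi(\cP,R)$ is a natural retract of $L\TC(R[t])$, Theorem~\ref{purity} gives (1).

The same resolution shows that $\Psi(M,R)=0$ when $M$ is connective and $K(h)$-acyclic. Thus $\Psi(-,R)$ inverts $K(h)$-equivalences. For any diagram, the map $\colim\tau_{\ge0}M_i\to L\colim M_i$ is such an equivalence, so colimits are preserved. Finally, norm maps for finite groups are invertible in both source and target. A colimit preserving functor between such categories preserves the corresponding limits \cite[Corollary 3.2.4]{CSY}.
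\end{proof}

\subsection{Shifts}

For a connective cyclotomic spectrum $X$, its \emph{shift} is $\sh X=\tau_{\ge0}(X^{tC_p})$. The Frobenius of $X$ lifts to a map $X\to\sh X$, and the Frobenius of $\sh X$ is defined as the composite $\sh X\to X^{tC_p}\to(\sh X)^{tC_p}$. The map of arrows formed by the two Frobenii factors through the identity arrow of $X^{tC_p}$. Hence the cofiber of $X\to\sh X$ has null Frobenius. The construction preserves commutative rings.

\begin{defn}
Let $U$ be a connective commutative cyclotomic ring. The $\TT$-action extends the identity of $U$ to an equivariant ring map $\THH(U)\to U$. Let $\theta$ be the composite
\[
U\longrightarrow\THH(U)\longrightarrow\THH(U)^{tC_p}\longrightarrow U^{tC_p},
\]
which does not depend on $\varphi_U$. We put $U^\natural=\tau_{\ge0}\Eq(\theta,\varphi_U)$.
\end{defn}

\begin{lem}\label{natural}
The equivariant map $\THH(U^\natural)\to U$ is a map of commutative cyclotomic rings.
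\end{lem}

\begin{proof}
We must identify two equivariant ring maps $\THH(U^\natural)\to U^{tC_p}$. The source is the free commutative ring with $\TT$-action on $U^\natural$, so it suffices to identify their restrictions to $U^\natural$. These are the restrictions of $\theta$ and $\varphi_U$.
\end{proof}

\begin{prop}\label{Phi}
Let $M$ be a $K(h)$-local commutative ring with Frobenius lift. Assume that it receives an equivariant ring map from a Lubin--Tate spectrum $E$ of height $h$ with trivial action. Put $U=\sh(\tau_{\ge0}M)$ and, for connective $R$,
\[
\Phi(R)=L\TC(U\otimes\THH(R)).
\]
\begin{enumerate}
\item If $R$ is $K(h)$-acyclic, then $\Psi(M,R)\to\Phi(R)$ is an equivalence.
\item The map $\Phi(R)\to\Phi(U^\natural\otimes R)$ has a natural retraction $\rho$, which is a ring map when $R$ is commutative.
\item $\Phi$ inverts $K(n)$-equivalences.
\end{enumerate}
\end{prop}

\begin{proof}
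Part (1) follows from Lemma~\ref{null}, and part (2) from Lemma~\ref{natural}.

The ring $U$ is $T(h)$-equivalent to $M^{tC_p}$, which is an algebra over the $T(h)$-acyclic ring $E^{tC_p}$. It is complex orientable, since it receives a ring map from $\tau_{\ge0}E$. The $U$-algebra $U^{tC_p}$ has the same two properties. In particular, $U^\natural$ is $T(h)$-acyclic.

Recall that $T(n)\otimes MU$ has the Bousfield class of $K(n)$ \cite{Hov}. So if $X$ is $K(n)$-acyclic, then $U\otimes X$ and $U^{tC_p}\otimes X$ are $T(n)$-acyclic, and therefore so is $U^\natural\otimes X$. Thus $U^\natural\otimes-$ takes $K(n)$-equivalences to $T(n)\oplus T(h)$-equivalences. By (1) and Proposition~\ref{Psi}(1), the functor $\Phi(U^\natural\otimes-)$ inverts $K(n)$-equivalences. So does its retract $\Phi$.
\end{proof}

\section{Frobenius Fixed Points}

We now construct coefficient rings adapted to a given Galois extension $B$, and use them to compute the Lubin--Tate homology of $\cK(B)$.

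\subsection{Lubin--Tate Rings}

A \emph{Lubin--Tate ring} of height $m$ is an even, weakly periodic, $K(m)$-local commutative ring spectrum in which $p,v_1,\dots,v_{m-1}$ is regular and whose \emph{residue ring} $\pi_0/(p,\dots,v_{m-1})$ is perfect. These form an ordinary category, equivalent to that of perfect $\FF_p$-algebras equipped with a formal group of exact height $m$ \cite[\S5]{Lur}. At height $h$, we write $E(O)$ for the ring attached to a perfect ring $O$ when the formal group is understood.

Let $F/\QQ_p$ be unramified of degree $h$, and reduce the Lubin--Tate formal group law of $pX+X^q$ modulo $p$. The resulting law over $\FF_q$ has $[p](x)=x^q$. Let $E=E(\FF_q)$. The automorphism group of the law is $G\cong\cO_D^\times$, where $D$ is a central division algebra of dimension $h^2$ over $\QQ_p$. It contains $H=\cO_F^\times$. Put
\[
\WW=E^{hG},\qquad A^\bullet=E^{\otimes_\WW(\bullet+1)}.
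\]
Thus $\WW$ is the unramified extension of $\Sph_{K(h)}$ with residue field $\FF_q$, and $A^s$ is a Lubin--Tate ring with residue ring $C(G^s,\FF_q)$ \cite{DH}. The algebra $E$ is descendable in the $K(h)$-local category \cite[Proposition 10.10]{Mat}. In the rest of this section, $A$ denotes one of the rings $A^s$, and all constructions are natural in the cosimplicial structure. When we need a coordinate $x$ or an $E$-algebra structure, we take it from the first tensor factor.

Let $\varphi$ be the endomorphism of $A^{B\TT}$ induced by the $p$-th power map. Modulo $(p,\dots,v_n)$ it is the substitution $x\mapsto x^q$. The $K(h)$-local colimit of its iterates is therefore a Lubin--Tate ring. Let $O_A$ be the $x$-adic completion of its residue ring, and put $k_A=O_A[1/x]$. Explicitly,
\[
O_A=C(G^s,\FF_q[[x^{1/p^\infty}]]),\qquad k_A=C(G^s,k),\qquad k:=\FF_q((x^{1/p^\infty})).
\]
We obtain a $\varphi$-equivariant ring map $A^{B\TT}\to E(O_A)$. On $k$, the map $\varphi$ is the $q$-th power Frobenius.

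\subsection{Perfect Coefficients}

Give $A$ and $A^{B\TT}$ the trivial action, so that the counit $A^{B\TT}\to A$ is an equivariant ring map. For a $K(h)$-local $A^{B\TT}$-module $X$, we get a spectrum with $\TT$-action
\[
M(X)=A\otimes_{A^{B\TT}}X .
\]
Its underlying spectrum is $X/x$, and $M(X)^{h\TT}$ is the $x$-completion of $X$. Write $\varphi_*$ for restriction of scalars along $\varphi$. The natural map
\begin{equation}\label{fix}
M(\varphi_*X)\longrightarrow M(X)^{hC_p}
\end{equation}
is an equivalence. Indeed, $(-)^{h\TT}$ is conservative on $A$-modules with $\TT$-action, and it takes both sides to the $x$-completion of $X$. So a map $X\to\varphi_*X$ determines a Frobenius lift on $M(X)$.

Call an $O_A$-algebra $O$ \emph{admissible} if it is perfect, $x$-adically complete and $x$-torsion-free. For such $O$ we put
\[
M(O)=M(E(O)),\qquad m(O)=\tau_{\ge0}M(O),\qquad U(O)=\tau_{\ge0}\big(m(O)^{tC_p}\big).
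\]
Then $L(m(O)^{h\TT})\simeq E(O)$ and $L(m(O)^{t\TT})\simeq E(O[1/x])$. By \eqref{fix} there is a cofiber sequence
\begin{equation}\label{norm}
m(O)_{hC_p}\longrightarrow m(\varphi_*O)\longrightarrow U(O).
\end{equation}
The first term has vanishing $C_p$-Tate construction, so
\begin{equation}\label{segal}
U(O)^{tC_p}\simeq m(\varphi_*O)^{tC_p}.
\end{equation}
In particular, $\theta$ lifts to a natural ring map $\theta\colon U(O)\to U(\varphi_*O)$. If $f\colon O\to\varphi_*O$ is a map of $O_A$-algebras, then $U(O)$ is the shift of $m(O)$. Under \eqref{segal}, its Frobenius is induced by $U(f)$.

\begin{prop}\label{TCU}
For $O$ and $f$ as above, there is a natural equivalence of commutative rings
\[
L\TC(U(O))\simeq\Eq\big(\mathrm{id},E(f)\colon E(O[1/x])\rightrightarrows E(O[1/x])\big).
\]
\end{prop}

\begin{proof}
The map $U(O)^{h\TT}\to(m(O)^{tC_p})^{h\TT}$ has bounded above cofiber, so $L(U(O)^{h\TT})\simeq E(O[1/x])$. By \eqref{segal}, the target of the two maps defining $\TC$ localizes to $E(\varphi_*O[1/x])$, which is the same ring. The Frobenius becomes $E(f)$.

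On homotopy fixed points, the second map in \eqref{norm} becomes the localization $E(O)\to E(O[1/x])$. By naturality of $\can$, its composite with $\can$ is the map from fixed points to the Tate construction of $m(\varphi_*O)$. This is the same localization. Hence $\can$ becomes the identity.
\end{proof}

The same residue ring appears one height lower.

\begin{prop}\label{residue}
For admissible $O$, the ring $L_{K(n)}U(O)$ is a Lubin--Tate ring of height $n$, with residue ring naturally isomorphic to $O[1/x]$.
\end{prop}

\begin{proof}
We may replace $U(O)$ by $M(O)^{tC_p}$, whose homotopy is $E(O)_*[1/x]/[p](x)$. This is even, and $p,\dots,v_{n-1}$ is regular on it.

Modulo this sequence, $E(O)_0$ is $O[[u]]$, where $u$ is a unit multiple of $v_n$ and $O$ is embedded by Teichm\"uller representatives. Write $\bar x\in O$ for the constant term of $x\in O[[u]]$. We have $[p](x)=x^{p^n}\xi$, where $\xi$ is the sum of $x^{q-p^n}$ and a unit multiple of $u$. Since $p$ divides $q-p^n$, it is also the sum of $\bar x^{q-p^n}$ and a unit multiple of $u$. As $O$ is $\bar x$-adically complete, Weierstrass division shows that $O\to O[[u]]/\xi$ is an isomorphism. In this quotient, $u$ is a unit multiple of $\bar x^{q-p^n}$, and so $x$ is a unit multiple of $\bar x$. Inverting $x$ therefore gives the perfect ring $O[1/\bar x]$, in which $u$ is invertible.
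\end{proof}

\subsection{Splitting a Galois Extension}

Fix a $K(n)$-local Galois extension $B$ of $\Sph_{K(n)}$ with finite group $\Gamma$, and put $b=\tau_{\ge0}B$. The extension splits over the Lubin--Tate spectrum $E_n$ of $\overline\FF_p$ \cite[Theorem 10.9]{Mat}. For any Lubin--Tate ring $R$ of height $n$, the map $R\to L_{K(n)}(R\otimes E_n)$ is a map of Lubin--Tate rings which is faithfully flat on residue rings. By descent, $L_{K(n)}(R\otimes B)$ is a Lubin--Tate ring whose residue ring is $\Gamma$-Galois over that of $R$.

\begin{defn}
Let $Y_A$ be the $\Gamma$-Galois $k_A$-algebra obtained in this way from $R=L_{K(n)}U(O_A)$. Let $Y_A^\circ$ be the integral closure of $O_A$ in $Y_A$.
\end{defn}

Writing $Y=Y_E$, we have $Y_A=C(G^s,Y)$ and $Y_A^\circ=C(G^s,Y^\circ)$. In particular, $Y_A^\circ$ is admissible. The cosimplicial structure gives a continuous semilinear action of $G$ on $Y$. For every admissible $O$, the classification of Lubin--Tate rings gives
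\begin{equation}\label{points}
\mathrm{Map}_{\mathrm{CAlg}}(B,L_{K(n)}U(O))\simeq\Hom_{k_A}(Y_A,O[1/x]).
\end{equation}
Let $\sigma\colon B\to L_{K(n)}U(Y_A^\circ)$ correspond to the identity of $Y_A$.

\begin{defn}
Let $f\colon Y_A\to\varphi_*Y_A$ be the map corresponding to $\theta\circ\sigma$ under \eqref{points}.
\end{defn}

Naturality of $\theta$ shows that $f$ is natural in $A$ and $\Gamma$-equivariant. It is thus a map of torsors, and hence bijective. It preserves $Y_A^\circ$, so it makes $U:=U(Y_A^\circ)$ a cyclotomic ring with $\Gamma$-action. By definition $\theta\circ\sigma\simeq U(f)\circ\sigma$. Since the spaces in \eqref{points} are discrete, $\sigma$ lifts uniquely to a $\Gamma$-equivariant map
\[
\sigma\colon B\longrightarrow L_{K(n)}U^\natural .
\]
Let $\Phi$ be the functor of Proposition~\ref{Phi} for $M=M(Y_A^\circ)$. The ring $\Phi(b)$ has two commuting actions of $\Gamma$, one through $b$ and one through $Y_A$.

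\begin{lem}\label{split}
There is an idempotent $\varepsilon\in\pi_0\Phi(b)$, natural in $A$, whose translates under either action of $\Gamma$ are orthogonal with sum $1$. The map $\Phi(\Sph)\to\Phi(b)[\varepsilon^{-1}]$ is an equivalence.
\end{lem}

\begin{proof}
By the Galois condition, the translates of $\sigma$ give a $K(n)$-equivalence
\[
U^\natural\otimes b\longrightarrow\prod_\Gamma\tau_{\ge0}L_{K(n)}U^\natural .
\]
The functor $\Phi$ preserves finite products. So Proposition~\ref{Phi}(3) gives $\Phi(U^\natural\otimes b)\simeq\prod_\Gamma\Phi(U^\natural)$. Let $\varepsilon$ be the image under $\rho$ of the idempotent indexed by the identity. Its translates under the action through $b$ are orthogonal with sum $1$. Since $\sigma$ is equivariant, $\varepsilon$ is fixed by the diagonal action, so the other action gives the same translates.

The map $\rho$ is surjective on homotopy groups, and by naturality it carries $\Phi(U^\natural)$ into the image of $\Phi(\Sph)$. Hence $\pi_*\Phi(\Sph)\to\varepsilon\,\pi_*\Phi(b)$ is surjective. An element of its kernel annihilates all translates of $\varepsilon$, because the action through $b$ fixes $\Phi(\Sph)$. It therefore vanishes in $\pi_*\Phi(b)$, and hence in $\prod_\Gamma\pi_*\Phi(U^\natural)$. It is then zero by Proposition~\ref{Phi}(2).
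\end{proof}

\begin{lem}\label{descend}
Give $A$ the trivial action and Frobenius lift. Then $\Psi(A,b)\to\Psi(M(Y_A^\circ),b)^{h\Gamma}$ is an equivalence, where $\Gamma$ acts through $Y_A$.
\end{lem}

\begin{proof}
By Proposition~\ref{Psi}(2), it suffices to show that $\Psi(-,b)$ inverts both maps in
\[
A\longrightarrow M(O_A)\longrightarrow M(Y_A^\circ)^{h\Gamma}.
\]
Note that $b$ is $K(h)$-acyclic. Since $M(-)$ is insensitive to $x$-completion, $M(O_A)$ is the colimit of the spectra $M(\varphi_*^jA^{B\TT})$. Both the transition maps and the Frobenius lifts are induced by $\varphi$. As for the shift, it follows that the cofiber of each transition map has null Frobenius lift. Lemma~\ref{null} then handles the first map.

The cofiber of the second map is $M(X)$, where $X$ is the cofiber of $E(O_A)\to E(Y_A^\circ)^{h\Gamma}$. Let $Z$ be a finite complex of type $h$. The module $X\otimes Z$ is $x$-complete. It vanishes after inverting $x$, because $Y_A/k_A$ is Galois and $(-)^{h\Gamma}$ preserves $K(h)$-local colimits. A derived complete torsion module has bounded torsion \cite[Tag 0CQY]{St}, so by periodicity one power of $x$ kills $\pi_*(X\otimes Z)$. The ring $\pi_*E^{B\TT}$ has finite global dimension, so a higher power of $x$ is null as an $E^{B\TT}$-module map. Now $M(X'/x)$ is an induced $\TT$-spectrum for every module $X'$. Hence $M(X)\otimes Z$ lies in the thick subcategory generated by induced $\TT$-spectra.

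Consider the functor $M'\mapsto L\big((\tau_{\ge0}M'\otimes\THH(b))^{t\TT}\big)$ on spectra with $\TT$-action. Changing $\tau_{\ge0}M'$ by a bounded spectrum does not affect its value, since the resulting error is a finite extension of $\ZZ$-modules. So this functor is exact and kills induced objects. It therefore kills $M(X)\otimes Z$, and hence $M(X)$. The corresponding homotopy orbits are $K(h)$-acyclic as well. Both terms defining $\Psi(M(X),b)$ thus vanish.
\end{proof}

\begin{thm}\label{formula}
There is an equivalence of cosimplicial commutative rings
\[
A^\bullet\otimes\cK(B)\simeq\Eq\big(\mathrm{id},E(f)\colon E(Y_{A^\bullet})\rightrightarrows E(Y_{A^\bullet})\big).
\]
\end{thm}

\begin{proof}
Theorems~\ref{purity} and \ref{colimits} identify $A\otimes\cK(B)$ with $\Psi(A,b)$. Consider the natural ring maps
\[
\Psi(A,b)\longrightarrow\Phi(b)^{h\Gamma}\longrightarrow\Phi(b)[\varepsilon^{-1}]\longleftarrow\Phi(\Sph),
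\]
where $\Gamma$ acts through $Y_A$. The first is an equivalence by Lemma~\ref{descend} and Proposition~\ref{Phi}(1). The other two are equivalences by Lemma~\ref{split}, which shows in particular that the action is coinduced. Proposition~\ref{TCU} computes the last term.
\end{proof}

\section{A Poincar\'e Duality Group}

This section is purely algebraic. We define $\Pi$, locate the Galois group of $F$ inside it, and transport local Tate duality from the subgroup to the whole group.

\subsection{The Group}

Let $k_0=\FF_q((x))$, with the faithful action of $G$ coming from $E^0(B\TT)/(p,\dots,v_n)$. Let $N$ be its absolute Galois group, which has $p$-cohomological dimension $1$.

\begin{defn}
Let $\Pi$ be the group of automorphisms of $k_0^{\mathrm{sep}}$ that restrict to an element of $G$ on $k_0$. It is an extension of $G$ by $N$. Let $\Pi_H$ be the preimage of $H$.
\end{defn}

Let $k'=k_0(\alpha)$ be a finite Galois extension. If $g\in G$ is close to $1$, then by Hensel's lemma the $g$-transform of the minimal polynomial of $\alpha$ has a unique root close to $\alpha$, and this root lies in $k'$. Thus the action of an open subgroup of $G$ extends continuously to $k'$. It follows that the $\Pi$-stable $k'$ are cofinal, and that the image of $\Pi$ in each $\mathrm{Aut}(k')$ is a finite extension of $G$ that splits over an open subgroup. The inverse limit topology makes $\Pi$ profinite.

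\begin{prop}\label{group}
\leavevmode
\begin{enumerate}
\item $\Pi$ has finite $p$-cohomological dimension.
\item There is an isomorphism $\Pi_H\cong\Gal(\overline F/F)$ under which $\Pi_H\to H$ is the Lubin--Tate character. The cyclotomic character is its composite with the norm $H\to\ZZ_p^\times$.
\end{enumerate}
\end{prop}

\begin{proof}
The preimage of a uniform open subgroup of $G$ has $p$-cohomological dimension at most $h^2+1$. By the Artin--Schreier theorem, an algebraically closed field of characteristic $p$ has no nontrivial automorphism of finite order. So $\Pi$ is torsion-free, and Serre's theorem on open subgroups \cite{Ser} gives (1).

The field of norms of the Lubin--Tate tower of $(F,p)$ is $k_0$, on which $a\in H$ acts by $x\mapsto[a](x)$. Moreover, $\Gal(\overline F/F)$ acts compatibly on $k_0^{\mathrm{sep}}$, and the subgroup fixing the tower maps isomorphically to $N$ (see \cite{Win} and \cite[\S1]{KR}). This is the isomorphism in (2). The last assertion is norm compatibility in local class field theory.
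\end{proof}

\subsection{Restriction to the Torus}

\begin{lem}\label{restrict}
Let $M$ be a compact $\ZZ/p^a$-module with a continuous action of an open subgroup $G_0\subset G$. Assume that $M$ is finitely generated over $\ZZ_p[[G_0\cap H]]$. Then restriction gives an isomorphism
\[
\colim_{G'}H^*(G';M)\xrightarrow{\ \sim\ }\colim_{G'}H^*(G'\cap H;M),
\]
where $G'$ runs over the open subgroups of $G_0$.
\end{lem}

\begin{proof}
Iwasawa algebras are Noetherian, so by d\'evissage we may assume $a=1$. For $m\ge l\ge2$, consider the uniform groups
\[
H_l=1+p^l\cO_F,\qquad G_{l,m}=1+p^l\cO_F+p^m\cO_D .
\]
It suffices to show, for each large $l$, that $\colim_mH^*(G_{l,m};M)\to H^*(H_l;M)$ is an isomorphism.

Let $\mathfrak a\subset\FF_p[[H_l]]$ and $\mathfrak b\subset\FF_p[[G_{l,m}]]$ be the augmentation ideals. The associated graded rings are commutative polynomial rings $\FF_p[\mathbf y]\subset\FF_p[\mathbf y,\mathbf z]$ \cite[Theorem 7.24]{DDMS}. The variables $\mathbf z$ can be represented by elements $g-1$ with $g\in1+p^m\cO_D$.

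Put $M_j=\mathfrak a^jM$, an open subgroup of $M$. By continuity and compactness, for all large $m$ we have $(g-1)M\subset M_2$ for every such $g$. Then $\mathbf z$ kills the degree zero part of $\mathrm{gr}_{\mathfrak b}M$. That part generates, so $\mathbf z$ kills the whole module. Hence $\mathfrak b^jM=M_j+\mathfrak b^{j+1}M$, and by completeness $\mathfrak b^jM=M_j$. Thus $\mathrm{gr}\,M$ is a finitely generated $\FF_p[\mathbf y]$-module, independent of $m$, on which $\mathbf z$ acts by zero.

Lift the Koszul complex to a filtered free resolution $P_\bullet$ of $\FF_p$ over $\FF_p[[G_{l,m}]]$, of length $h^2$ \cite[V.2]{Laz}. Let $\mathrm{Fil}^j\subset\Hom(P_\bullet,M)$ be the subcomplex given in degree $i$ by $\Hom(P_i,M_{j+i})$. The associated graded complex is the Koszul complex of $\mathbf y$ on $\mathrm{gr}\,M$, tensored with an exterior algebra on $h^2-h$ generators. Its cohomology is finite-dimensional and independent of $m$. So there is a $j_0$, \emph{independent of $m$}, such that $\mathrm{Fil}^j$ is acyclic for $j\ge j_0$. The inclusions
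\[
\Hom(P_\bullet,M_{j+h^2})\subset\mathrm{Fil}^j\subset\Hom(P_\bullet,M_j)
\]
show that $H^*(G_{l,m};M_{j+h^2})\to H^*(G_{l,m};M_j)$ is zero for these $j$. The same argument applies to $H_l$.

Thus both cohomological functors $\colim_mH^*(G_{l,m};-)$ and $H^*(H_l;-)$ take $\{M_j\}$ to a pro-zero system. They therefore take $M\to\{M/M_j\}$ to a pro-isomorphism. They agree on the finite modules $M/M_j$, since $\bigcap_mG_{l,m}=H_l$. Hence they agree on $M$.
\end{proof}

\subsection{Duality}

\begin{thm}\label{PD}
There is a $\Pi$-module $\mu\cong\QQ_p/\ZZ_p$, whose restriction to $\Gal(\overline F/F)$ is $\mu_{p^\infty}$, with the following property. For every open subgroup $P\subset\Pi$ and every $P$-module $M$ of finite $p$-power order, the cup product
\[
H^s(P;M)\times H^{d-s}(P;\Hom(M,\mu))\longrightarrow H^d(P;\mu)\cong\QQ_p/\ZZ_p
\]
is a perfect pairing of finite groups. Moreover, $N$ acts trivially on $\mu$, and $\mu[p]\otimes\FF_q\cong\FF_q(e)$.
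\end{thm}

\begin{proof}
Fix $a\ge1$. For $N'\subset N$ open, and normal in $\Pi$, put $W_{N'}=H^1(N';\ZZ/p^a)$. Small uniform open subgroups $G'\subset G$ lift to $\Pi/N'$, and any two lifts agree on an open subgroup. Let $P$ be the preimage of such a lift. These $P$ are cofinal among the open subgroups of $\Pi$.

We first prove finiteness. The group $P\cap\Pi_H$ is the Galois group of a $p$-adic field, so its cohomology with coefficients in $\ZZ/p^a$ is finite. So is that of $G'\cap H$. The five-term exact sequence shows that $W_{N'}^{G'\cap H}$ is finite. By Nakayama's lemma, $W_{N'}^\vee$ is finitely generated over $\ZZ_p[[G'\cap H]]$, and hence over $\ZZ_p[[G']]$. So $H^*(G';W_{N'})$ is finite, and therefore so is $H^*(P;\ZZ/p^a)$. Finiteness for arbitrary open subgroups and finite coefficients follows by the Hochschild--Serre spectral sequence.

Next, put
\[
\mathcal D_i(\Pi)=\colim_PH^i(P;\ZZ/p^a)^\vee,
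\]
with transition maps dual to corestriction, and define $\mathcal D_i(\Pi_H)$ in the same way. The Hochschild--Serre spectral sequence for $N'\subset P$ has two rows. The row with coefficients $H^0(N';\ZZ/p^a)$ disappears in the colimit, because corestriction acts on it by indices of subgroups and $p^\infty$ divides the order of $N$. Now apply Lazard's Poincar\'e duality for $G'$ and $G'\cap H$ \cite[V.2.5.8]{Laz}, under which corestriction is dual to restriction. We obtain
\begin{align*}
\mathcal D_{i+1}(\Pi)&\cong\colim_{N'}\colim_{G'}H^{h^2-i}(G';W_{N'}^\vee),\\
\mathcal D_{i+1}(\Pi_H)&\cong\colim_{N'}\colim_{G'}H^{h-i}(G'\cap H;W_{N'}^\vee).
\end{align*}
These isomorphisms are $\Pi_H$-equivariant, since the adjoint actions of $H$ on the Lie algebras $D$ and $F$ have determinant one. Lemma~\ref{restrict} now gives an equivariant isomorphism
\[
\mathcal D_{i+h^2-h}(\Pi)\cong\mathcal D_i(\Pi_H).
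\]
By local Tate duality, the right side is $\mu_{p^a}$ for $i=2$ and vanishes otherwise.

So $\mathcal D_i(\Pi)$ vanishes for $i\ne d$. Since $\Pi$ has finite $p$-cohomological dimension, that dimension is $d$. By Tate's criterion \cite[Theorem 3.4.6]{NSW}, the vanishing in lower degrees implies the stated duality, with dualizing module $\mu=\colim_a\mathcal D_d(\Pi)$.

By Proposition~\ref{group}(2), $N$ acts trivially on $\mu$. A character $G\to\FF_q^\times$ is determined by its restriction to $\mu_{q-1}\subset H$. There the norm is the $e$-th power map, which gives the last assertion.
\end{proof}

\section{Arithmetic Duality}

We now rewrite Theorem~\ref{formula} in terms of $\Pi$, and deduce the results of the introduction.

\subsection{The Spectral Sequence}

Let $\Omega$ be the completed algebraic closure of $k$. The group $\Pi$ acts continuously and diagonally on $Y_\Omega:=Y\otimes_k\Omega$. Extend $f$ to $Y_\Omega$ by the $q$-th power map on $\Omega$. This commutes with $\Pi$.

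\begin{defn}
We put $\cL_B=(Y_\Omega)^{f=1}$.
\end{defn}

By Lang's theorem, $\cL_B\otimes_{\FF_q}\Omega\cong Y_\Omega$, and $f-1$ is surjective on $Y_\Omega$. So $\cL_B$ is an \'etale $\FF_q$-algebra of degree $|\Gamma|$. Its trace form is perfect and $\Pi$-invariant. Theorem~\ref{PD} therefore gives the following.

\begin{cor}\label{cup}
The pairing $H^s(\Pi;\cL_B(t))\times H^{d-s}(\Pi;\cL_B(e-t))\to H^d(\Pi;\FF_q(e))\cong\FF_q$ is a perfect pairing of finite-dimensional vector spaces.
\end{cor}

For a $K(h)$-local $\WW$-module $X$, write $E_*X=\pi_*(E\otimes_\WW X)$.

\begin{thm}\label{ss}
If $E_*X$ is finite in each degree, there is a strongly convergent spectral sequence
\[
E_2^{s,t}=H^s\big(\Pi;W(\cL_B)\otimes_{W(\FF_q)}E_tX\big)\Longrightarrow\pi_{t-s}(\cK(B)\otimes X),
\]
natural in $X$ and compatible with pairings.
\end{thm}

\begin{proof}
By descent along $\WW\to E$ and Theorem~\ref{formula}, the spectrum $\cK(B)\otimes X$ is the limit of the diagram
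\[
E(Y_{A^\bullet})\otimes_\WW X\rightrightarrows E(Y_{A^\bullet})\otimes_\WW X .
\]
Filtering each term by its Whitehead tower gives a spectral sequence compatible with pairings. Put $M=E_tX$. By flatness, $E_2^{*,t}$ is the cohomology of the fiber of $f-1$ on the continuous cochain complex $C^*(G;W(Y)\otimes M)$. We identify this by the method used for Herr's complex \cite{Her}.

The maps
\[
C^*(G;W(Y)\otimes M)^{f=1}\longrightarrow C^*(\Pi;W(Y_\Omega)\otimes M)^{f=1}\longleftarrow C^*(\Pi;W(\cL_B)\otimes M)
\]
respect products. Here $(-)^{f=1}$ denotes the derived equalizer. We claim that both are quasi-isomorphisms. All three complexes are exact in $M$, so we may assume $pM=0$.

Let $\fm$ denote the topologically nilpotent elements of $Y$ or of $Y_\Omega$. Since $f$ multiplies valuations by $q$, the series $\sum_jf^j$ inverts $1-f$ on cochains with values in $\fm\otimes M$. We may therefore replace $Y$ and $Y_\Omega$ by the discrete modules $Y/\fm$ and $Y_\Omega/\fm$. On the latter, $f-1$ is surjective with kernel $\cL_B$. This handles the second map.

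For the first map, by Hochschild--Serre and Shapiro's lemma it suffices to show the following: if $k''/k'$ is a Galois extension of finite extensions of $k$, then $\fm_{k''}$ has no higher Galois cohomology. Choose an integral element of $k''$ with nonzero trace. Its $p$-power roots have traces of arbitrarily small valuation. So $\fm_{k'}$ kills the higher cohomology of $\cO_{k''}$. As $\fm_{k''}$ is a colimit of copies of $\cO_{k''}$ along multiplication by elements of $\fm_{k'}$, its higher cohomology vanishes.

Finally, by Theorem~\ref{PD}, the $E_2$-page is finite in each bidegree and vanishes for $s>d$. This gives strong convergence.
\end{proof}

For $X=\WW\otimes V$ with $V$ a Smith--Toda ring, we have $E_{2t}X=\FF_q(t)$, and the odd groups vanish. This completes the proof of Theorem~\ref{C}.

\subsection{The Pairing at Large Primes}

\begin{thm}\label{pairing}
Let $V$ be a Smith--Toda ring and assume $2p-1>d$. Then the spectral sequence for $R_*=\FF_q\otimes V_*\cK(B)$ collapses. Any linear form $R_{2e-d}\to\FF_q$ extending the trace on $H^d(\Pi;\cL_B(e))$ makes the pairings $R_i\times R_{2e-d-i}\to\FF_q$ perfect.
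\end{thm}

\begin{proof}
Let $\omega\in\ZZ_p^\times$ be a primitive $(p-1)$-st root of unity. Multiplication by $\omega$ on formal groups defines a natural automorphism of all Lubin--Tate rings, which is the identity on residue rings. It acts on the diagram in Theorem~\ref{formula}, and hence on the spectral sequence. Up to replacing $\omega$ by its inverse, it acts on $E_2^{s,2t}$ by $\omega^t$. So $d_r=0$ unless $2p-2$ divides $r-1$. A nonzero differential would then have $r\ge2p-1>d$, which is impossible.

Thus $R_*$ has a multiplicative filtration vanishing above $d$, and $H^d(\Pi;\cL_B(e))$ is a subgroup of $R_{2e-d}$. With respect to this filtration, the pairing is block triangular. Its diagonal blocks are the perfect pairings of Corollary~\ref{cup}.
\end{proof}

\subsection{The Dualizing Module at All Primes}

\begin{thm}\label{gorenstein}
For every finite complex $Z$ of type $h$, the homotopy groups of $\cK(B)\otimes Z$ are finite. The $K(h)$-local $\cK(B)$-module $J=\Hom(\cK(B),I_h)$ is invertible.
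\end{thm}

\begin{proof}
Finiteness follows from Theorem~\ref{ss} with $X=\WW\otimes Z$.

For invertibility, choose a generalized Moore spectrum $Z$ of type $h$ with an $\mathbb E_2$-ring structure \cite{Bur}. For $j\ge1$, let $G_j=1+p^j\cO_D$, with preimage $\Pi_j\subset\Pi$. Put
\[
R_j=\cK(B)\otimes E^{hG_j}\otimes Z,\qquad R=\colim_jR_j\simeq\cK(B)\otimes E\otimes Z .
\]
The finite Galois extensions $E^{hG_j}$ are self-dual by their trace forms \cite[\S6.4]{RogG}, and the maps between them are dual to transfers. Writing $Z^*$ for the Spanier--Whitehead dual, we get compatible $R_j$-linear equivalences $J\otimes E^{hG_j}\otimes Z^*\simeq\Hom(R_j,I_h)$. Hence
\[
\pi_*(J\otimes E\otimes Z^*)\cong\colim_j(\pi_{-*}R_j)^\vee
\]
as $\pi_*R$-modules, with transition maps dual to transfers.

Put $\Lambda=W(\cL_B)\otimes_{W(\FF_q)}\pi_*(E\otimes Z)$. By Shapiro's lemma, the spectral sequence of $R_j$ has $E_2$-page $H^*(\Pi_j;\Lambda)$, and transfers induce corestriction. We take two colimits of these spectral sequences. Both converge, because all filtrations have length at most $d$. The colimit along restriction converges to $\pi_*R$ and has $E_2$-page $H^*(N;\Lambda)$. The colimit of the duals is a module over it and converges to $\pi_*(J\otimes E\otimes Z^*)$. By Theorem~\ref{PD}, its $E_2$-page is
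\[
\colim_jH^s(\Pi_j;\Lambda)^\vee\cong H^{d-s}(N;\Hom(\Lambda,\mu)).
\]
Both pages lie on two adjacent lines, so both spectral sequences collapse.

The ring $\pi_0(E\otimes Z)$ is an Artinian complete intersection, so it is isomorphic to its Pontryagin dual. The group $N$ acts trivially on this ring and on $\mu$, and it preserves the trace of $W(\cL_B)$. So $\Hom(\Lambda,\mu)$ is free over $\Lambda$ on an $N$-invariant generator. The second $E_2$-page is therefore free of rank one over the first. It follows that $J\otimes E\otimes Z^*$ is a shift of $R$ as an $R$-module. Since $E\otimes Z^*$ is a shift of $E\otimes Z$ as an $E\otimes Z$-module, the same holds for $J\otimes E\otimes Z$.

Now work in $K(h)$-local modules over $\cK(B)\otimes E$, and put $J'=J\otimes E$. Since $J'\otimes Z$ is compact, the internal functor $\Hom(J',-)$ preserves colimits. The unit generates, so $J'$ is dualizable. Its evaluation map becomes an equivalence after tensoring with $Z$, so $J'$ is invertible. Finally, invertibility descends along the descendable algebra $E$. Hence $J$ is invertible.
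\end{proof}

\begin{thebibliography}{BMCSY}

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus. On the Beilinson fiber square. \emph{Duke Math. J.} 171 (2022).

\bibitem[AR]{AR} C.~Ausoni and J.~Rognes. Algebraic $K$-theory of topological $K$-theory. \emph{Acta Math.} 188 (2002).

\bibitem[BHLS]{BHLS} R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank. $K$-theoretic counterexamples to Ravenel's telescope conjecture. arXiv:2310.17459.

\bibitem[BMCSY]{BMCSY} S.~Ben-Moshe, S.~Carmeli, T.~M. Schlank and L.~Yanovski. Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory. arXiv:2309.07123.

\bibitem[BMR+]{BMR} T.~Barthel, L.~Mann, R.~Ray, T.~M. Schlank, A.~Senger, J.~Weinstein and X.~Zhou. On the chromatic splitting conjecture in coheight $1$. arXiv:2611.27879.

\bibitem[Bur]{Bur} R.~Burklund. Multiplicative structures on Moore spectra. arXiv:2203.14787.

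\bibitem[CMM]{CMM} D.~Clausen, A.~Mathew and M.~Morrow. $K$-theory and topological cyclic homology of henselian pairs. \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem[CMNN]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel. Descent and vanishing in chromatic algebraic $K$-theory via group actions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem[CSY]{CSY} S.~Carmeli, T.~M. Schlank and L.~Yanovski. Ambidexterity in chromatic homotopy theory. \emph{Invent. Math.} 228 (2022).

\bibitem[DDMS]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal. \emph{Analytic pro-$p$ groups}, 2nd edition. Cambridge University Press, 1999.

\bibitem[DH]{DH} E.~Devinatz and M.~Hopkins. Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups. \emph{Topology} 43 (2004).

\bibitem[DHLY]{DHLY} S.~K. Devalapurkar, J.~Hahn, D.~J. Lee and A.~Yuan. Descendability of $L_{T(2)}K(L_{K(1)}\Sph)$. In \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

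\bibitem[DR]{DR} S.~K. Devalapurkar and A.~Raksit. $\THH(\ZZ)$ and the image of $J$. Preprint, 2025.

\bibitem[Her]{Her} L.~Herr. Sur la cohomologie galoisienne des corps $p$-adiques. \emph{Bull. Soc. Math. France} 126 (1998).

\bibitem[Hov]{Hov} M.~Hovey. Bousfield localization functors and Hopkins' chromatic splitting conjecture. \emph{Contemp. Math.} 181 (1995).

\bibitem[HRW]{HRW} J.~Hahn, A.~Raksit and D.~Wilson. A motivic filtration on the topological cyclic homology of commutative ring spectra. arXiv:2206.11208.

\bibitem[KR]{KR} M.~Kisin and W.~Ren. Galois representations and Lubin--Tate groups. \emph{Doc. Math.} 14 (2009).

\bibitem[Laz]{Laz} M.~Lazard. Groupes analytiques $p$-adiques. \emph{Publ. Math. IH\'ES} 26 (1965).

\bibitem[LMMT]{LMMT} M.~Land, A.~Mathew, L.~Meier and G.~Tamme. Purity in chromatically localized algebraic $K$-theory. \emph{J. Amer. Math. Soc.} 37 (2024).

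\bibitem[Lur]{Lur} J.~Lurie. Elliptic cohomology II: Orientations. 2018.

\bibitem[Mat]{Mat} A.~Mathew. The Galois group of a stable homotopy theory. \emph{Adv. Math.} 291 (2016).

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze. On topological cyclic homology. \emph{Acta Math.} 221 (2018).

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg. \emph{Cohomology of number fields}, 2nd edition. Springer, 2008.

\bibitem[Rog08]{RogG} J.~Rognes. Galois extensions of structured ring spectra. \emph{Mem. Amer. Math. Soc.} 192 (2008).

\bibitem[Rog14a]{RogI} J.~Rognes. Algebraic $K$-theory of strict ring spectra. \emph{Proceedings of the International Congress of Mathematicians, Seoul 2014}, Vol.~II.

\bibitem[Rog14b]{RogR} J.~Rognes. Chromatic redshift. arXiv:1403.4838.

\bibitem[Ser]{Ser} J.-P. Serre. Sur la dimension cohomologique des groupes profinis. \emph{Topology} 3 (1965).

\bibitem[Sta]{St} \emph{The Stacks Project}.

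\bibitem[Tho]{Tho} R.~W. Thomason. Algebraic $K$-theory and \'etale cohomology. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 18 (1985).

\bibitem[Win]{Win} J.-P. Wintenberger. Le corps des normes de certaines extensions infinies de corps locaux; applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 16 (1983).

\bibitem[Yua]{Yuan} A.~Yuan. Examples of chromatic redshift in algebraic $K$-theory. \emph{J. Eur. Math. Soc.} (2024).

\end{thebibliography}

\end{document}
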